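\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\Chr}{\operatorname{Chr}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\uhp}{\mathord{\upharpoonright}}
\newcommand{\smf}{{}^\smallfrown}
\newcommand{\mc}{\mathcal}

\title{Trees, separators and infinite connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, in ZFC, a triangle free graph of chromatic number $\omega_1$ which has no $\omega$-connected subgraph at all, countable or uncountable. This settles the most general form of a problem of Erd\H os and Hajnal. The example is sharp: every graph of chromatic number $\omega_2$ has an $\omega$-connected subgraph of chromatic number $\omega_2$. In general, for infinite cardinals $\kappa$ and $\lambda$, chromatic number $\lambda$ forces a $\kappa$-connected subgraph if and only if $\lambda>\kappa^+$.
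\end{abstract}

\section{Introduction}

A colouring of the vertices of a graph $G$ is \emph{good} if adjacent vertices receive different colours, and the \emph{chromatic number} $\Chr(G)$ is the smallest number of colours in a good colouring. We study how much connectivity a large chromatic number forces on some subgraph of $G$.

For finite graphs, a theorem of Mader \cite{mader} shows that large chromatic number yields a $k$-connected subgraph. Alon, Kleitman, Saks, Seymour and Thomassen \cite{AKSST} proved that this subgraph can be chosen to have large chromatic number itself. The infinite theory starts with Erd\H os and Hajnal \cite{EH66}, who found $K_{n,\omega_1}$ in every uncountably chromatic graph for all finite $n$. They asked whether such a graph must have an uncountably chromatic $\omega$-connected subgraph, first for graphs of size $\omega_1$ \cite{EH66} and later with no restriction on the size \cite{EH85}.

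Komj\'ath obtained uncountably chromatic $n$-connected subgraphs for every finite $n$ \cite{K86}, and showed that the question for graphs of size $\omega_1$ is independent of ZFC \cite{K88,K13}. Thomassen \cite{thomassen} proved that the answer is positive for edge-connectivity. The question from \cite{EH85} was answered by D.~T.~Soukup \cite[Theorem 3.5]{soukup}, who built in ZFC a graph of chromatic number $\omega_1$ and size continuum with no \emph{uncountable} $\omega$-connected subgraph. Bowler and Pitz \cite{BP} later gave a short construction of such a graph. Both examples contain infinite complete subgraphs. Both papers end by asking whether every uncountably chromatic graph has an $\omega$-connected subgraph of any size; see \cite[Problem 6.4]{soukup} and \cite[Remark (3)]{BP}.

We show that the answer is no. Theorem \ref{main} gives, for every infinite cardinal $\kappa$, \emph{a triangle free graph of chromatic number $\kappa^+$ and size $2^\kappa$ with no $\kappa$-connected subgraph}. The graph is a transfinite, self-similar version of the finite twincut graphs of Bonnet, Bourneuf, Duron, Geniet, Thomass\'e and Trotignon \cite{twincut}, which in turn refine the construction of Zykov \cite{zykov}. From \cite{twincut} we take the idea of arranging copies of a graph along a tree and adding a vertex for each branch. Passing to a cone of a tree on which a colouring has stabilized is a device used in \cite[Sections 5 and 6]{soukup}.

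It is then natural to ask whether the chromatic number of such a graph can be made larger. In Section \ref{upper} we prove that it cannot: \emph{if $\Chr(G)>\lambda\geq\kappa^+$, then $G$ has a $\kappa$-connected subgraph of chromatic number greater than $\lambda$} (Theorem \ref{main2}). No assumption is made on cardinal arithmetic or on the size of $G$. In particular, the question of Erd\H os and Hajnal has a positive answer once $\omega_1$ is replaced by $\omega_2$.

In Section \ref{odd} we remove all short odd cycles from our example and show that it omits the graph $H_{\omega,\omega+2}$. Thus a single graph improves both Theorem 3.5 and the triangle free example of Theorem 5.5 in \cite{soukup}. The graphs of \cite[Theorem 4.3]{soukup} and \cite{BP} have a further property: every uncountable set contains two vertices which are joined by only finitely many independent paths in the whole graph. Our example does not have this property, and in Section \ref{linked} we prove that no example can, since together with uncountable chromatic number it forces an infinite complete subgraph. Section \ref{remarks} contains remarks on the size of the example.

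\section{Preliminaries}

We work in ZFC, and $\kappa$ is always an infinite cardinal. Our set theoretic notation follows \cite{kunen}. For transfinite sequences we write $s\leq t$ if $s$ is an initial segment of $t$, and $t\smf q$ is the sequence $t$ followed by the single term $q$. If $A$ is a set of vertices of $G$, then $G[A]$ is the subgraph induced on $A$, and $N(A)$ is the set of vertices outside $A$ which have a neighbour in $A$. We write $N(x)$ for $N(\{x\})$.

\begin{definition}
A graph $H$ is \emph{$\kappa$-connected} iff it has at least $\kappa$ vertices and $H-F$ is connected for every set $F$ of fewer than $\kappa$ vertices.
\end{definition}

Equivalently, $H$ has at least two vertices and any two of them are joined by $\kappa$ many independent (that is, internally disjoint) paths.

\begin{definition}
The \emph{colouring number} $\Col(G)$ is the least cardinal $\mu$ such that, in some well ordering of the vertices, every vertex has fewer than $\mu$ earlier neighbours.
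\end{definition}

Colouring greedily shows that $\Chr(G)\leq\Col(G)$. We will bound colouring numbers by the following standard closure argument.

\begin{lemma}\label{closure}
Let $G$ be a graph on $V$ and let $\Phi:V\times V\to[V]^{\leq\kappa}$. Call $W\subseteq V$ \emph{closed} iff $\Phi(x,y)\subseteq W$ for all $x,y\in W$. Suppose that whenever $W$ is closed, every $v\in V\setminus W$ has at most $\kappa$ neighbours in $W$. Then $\Col(G)\leq\kappa^+$.
\end{lemma}

\begin{proof}
We prove $\Col(G[Z])\leq\kappa^+$ for all $Z\subseteq V$ by induction on $\lambda=|Z|$. This is clear if $\lambda\leq\kappa$. Otherwise write $Z=\{z_\xi:\xi<\lambda\}$ and let $W_\xi$ be the smallest closed set containing $\{z_\zeta:\zeta<\xi\}$. These sets form a continuous increasing chain with $W_0=\emptyset$ and $|W_\xi|\leq|\xi|+\kappa<\lambda$. So the sets $Z_\xi=Z\cap(W_{\xi+1}\setminus W_\xi)$ partition $Z$. Well order each $Z_\xi$ by the inductive hypothesis and concatenate these orders. A vertex of $Z_\xi$ has at most $\kappa$ earlier neighbours in $Z_\xi$ and at most $\kappa$ neighbours in $W_\xi$.
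\end{proof}

\section{A graph without $\kappa$-connected subgraphs}\label{example}

Let $\Lambda$ be the cardinal $2^\kappa$. Let $Q={}^{<\kappa}\Lambda$ be the set of sequences from $\Lambda$ of length less than $\kappa$, and let $T={}^{<\kappa^+}Q$ be the tree of sequences from $Q$ of length less than $\kappa^+$. Our vertex set is
$$V=T\times{}^{\kappa}\Lambda .$$
The \emph{address} of a vertex $v=(t,b)$ is $a(v)=t$. For $t\in T$, the \emph{cone} above $t$ is
$$V_t=\{v\in V:t\leq a(v)\}.$$
It is the disjoint union of the set of vertices with address $t$ and the cones $V_{t\smf q}$ for $q\in Q$. Since $(2^\kappa)^\kappa=2^\kappa\geq\kappa^+$, every cone has size $2^\kappa$. Fix a bijection $e_t:\Lambda\to V_t$ for each $t\in T$.

\begin{definition}
For $v=(t,b)\in V$ and $\alpha<\kappa$ let
$$c_\alpha(v)=e_{t\smf(b\uhp\alpha)}\bigl(b(\alpha)\bigr),$$
and let $C_v=\{c_\alpha(v):\alpha<\kappa\}$. The graph $X_\kappa$ has vertex set $V$, and its edges are the pairs $\{v,u\}$ with $u\in C_v$.
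\end{definition}

Thus $b\uhp\alpha$ selects one of the cones immediately above $t$, and $b(\alpha)$ selects the neighbour of $v$ inside that cone.

\begin{obs}\label{basic}
The graph $X_\kappa$ has the following properties.
\begin{enumerate}
\item If $u\in C_v$ then $a(v)<a(u)$. So adjacent vertices have distinct, comparable addresses.
\item Distinct members of $C_v$ lie in distinct cones of the form $V_{a(v)\smf q}$. So they have incomparable addresses, and $C_v$ is independent.
\item $X_\kappa$ is triangle free.
\item If $H$ is a connected subgraph and $t$ has minimal length among the addresses of vertices of $H$, then $V(H)\subseteq V_t$.
\end{enumerate}
\end{obs}

\begin{proof}
The first two items are immediate from the definition. If $v$ has the shortest address in a triangle, then the other two vertices are in $C_v$, contradicting (2). For (4), let $u\in V(H)\cap V_t$ and let $w$ be a neighbour of $u$ in $H$. Then $a(w)$ is comparable with $a(u)$, hence with $t$, and it is not shorter than $t$. So $w\in V_t$, and (4) follows as $H$ is connected.
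\end{proof}

\begin{lemma}\label{nocon}
$X_\kappa$ has no $\kappa$-connected subgraph.
\end{lemma}

\begin{proof}
Suppose that $H$ is a $\kappa$-connected subgraph. Choose $v=(t,b)\in V(H)$ with $t$ of minimal length, so that $V(H)\subseteq V_t$. For $\alpha<\kappa$ let $F_\alpha=\{c_\beta(v):\beta<\alpha\}$ and
$$W_\alpha=\{(t,b'):b\uhp\alpha\leq b'\}\ \cup\ \bigcup\{V_{t\smf q}:q\in Q,\ b\uhp\alpha\leq q\}.$$

\begin{claim}
If $u\in W_\alpha$ and $w\in V_t$ are adjacent, then $w\in W_\alpha\cup F_\alpha$.
\end{claim}

\begin{proof}
First let $u=(t,b')$. As $w\in V_t$, we have $w=c_\beta(u)$ for some $\beta<\kappa$. If $\beta<\alpha$ then $b'\uhp(\beta+1)=b\uhp(\beta+1)$, so $w=c_\beta(v)\in F_\alpha$. If $\beta\geq\alpha$ then $w\in V_{t\smf(b'\uhp\beta)}\subseteq W_\alpha$.

Now let $u\in V_{t\smf q}$ where $b\uhp\alpha\leq q$. The address of $w$ extends $t$ and is comparable with $a(u)$. So either $w\in V_{t\smf q}\subseteq W_\alpha$, or $w=(t,b')$ for some $b'$. In the second case $u=c_\beta(w)$ for some $\beta$, so $q=b'\uhp\beta$. Hence $b\uhp\alpha\leq b'$ and $w\in W_\alpha$.
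\end{proof}

Since $|F_\alpha|<\kappa$, the graph $H-F_\alpha$ is connected, and it contains $v\in W_\alpha$. By the claim, $V(H)\subseteq W_\alpha\cup F_\alpha\subseteq W_\alpha\cup C_v$. This holds for every $\alpha<\kappa$. Moreover $\bigcap_{\alpha<\kappa}W_\alpha=\{v\}$, because each $q\in Q$ has length less than $\kappa$. So $V(H)\subseteq\{v\}\cup C_v$. Then $H-v$ is an infinite graph with no edges, a contradiction.
\end{proof}

For the chromatic number we need one more lemma. The parameter $Z$ will be used in Section \ref{odd}.

\begin{lemma}\label{stable}
Let $f:V\to\kappa$, $Z\subseteq V$ and $r\in T$. Then there is $t\geq r$ such that $f[Z\cap V_s]=f[Z\cap V_t]$ for all $s\geq t$.
\end{lemma}

\begin{proof}
The set $f[Z\cap V_t]$ can only shrink as $t$ is extended, and the union of a chain of at most $\kappa$ elements of $T$ is in $T$. If the lemma failed, we could therefore build an increasing sequence $(t_\xi:\xi<\kappa^+)$ above $r$ along which the sets $f[Z\cap V_{t_\xi}]$ strictly decrease. This is impossible for subsets of $\kappa$.
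\end{proof}

\begin{theorem}\label{main}
For every infinite cardinal $\kappa$, the graph $X_\kappa$ is triangle free, has size $2^\kappa$ and chromatic number $\kappa^+$, and has no $\kappa$-connected subgraph. In particular, there is a graph of chromatic number $\omega_1$ and size continuum with no $\omega$-connected subgraph.
\end{theorem}

\begin{proof}
Only the chromatic number remains to be computed. Colouring each vertex by the length of its address shows that $\Chr(X_\kappa)\leq\kappa^+$.

Let $f:V\to\kappa$ be any colouring. By Lemma \ref{stable} there is $t\in T$ such that $f[V_s]=f[V_t]$ for all $s\geq t$. Define $b\in{}^\kappa\Lambda$ by recursion. Suppose that $b\uhp\alpha$ is defined and let $s=t\smf(b\uhp\alpha)$. If $\alpha\in f[V_t]=f[V_s]$, choose $b(\alpha)$ with $f(e_s(b(\alpha)))=\alpha$. Otherwise let $b(\alpha)=0$.

Now let $v=(t,b)$ and $\alpha=f(v)$. Then $\alpha\in f[V_t]$, so $f(c_\alpha(v))=\alpha$. The edge $\{v,c_\alpha(v)\}$ shows that $f$ is not good.
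\end{proof}

\section{Connectivity from larger chromatic number}\label{upper}

Fix a graph $G$ with vertex set $V$; the notation of Section \ref{example} is not in force here. As in the finite theory, we split $G$ along small separators for as long as possible. The difficulty is that the separators accumulate along a transfinite branch. We control this by a rule that decides which side of each split keeps the separator as its own.

We define by recursion a tree $U$ of transfinite $0$--$1$ sequences and sets $A_t\subseteq V$ for $t\in U$. Start with $A_\emptyset=V$. A sequence $t$ of limit length is in $U$ iff all its proper initial segments are, and then $A_t=\bigcap_{s<t}A_s$.

If $|A_t|<\kappa$ or $G[A_t]$ is $\kappa$-connected, then $t$ is a leaf of $U$ and we put $S_t=\emptyset$. Otherwise $t\smf0$ and $t\smf1$ are in $U$. We choose proper subsets $A_{t\smf0}$ and $A_{t\smf1}$ of $A_t$, whose union is $A_t$, such that
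$$S_t=A_{t\smf0}\cap A_{t\smf1}$$
has size less than $\kappa$ and no edge joins $A_{t\smf0}\setminus S_t$ to $A_{t\smf1}\setminus S_t$. The sets $A_t$ strictly decrease along branches, so the recursion terminates.

It remains to say which of the two sides is called $A_{t\smf0}$. Let
$$R_t=A_t\cap\bigcup\{S_s:s\smf1\leq t\}.$$
The sets $R_r\cap A_t$ increase with $r\leq t$. If $t$ is not a leaf and $R_t\not\subseteq S_t$, take the shortest $r\leq t$ with $R_r\cap A_t\not\subseteq S_t$, pick $x_t\in(R_r\cap A_t)\setminus S_t$, and name the sides so that $x_t\in A_{t\smf0}$. If $R_t\subseteq S_t$, name them arbitrarily. Thus for every non-leaf $t$ and every $r\leq t$,
\begin{equation}\label{rule}
R_r\cap A_t\not\subseteq S_t\quad\Longrightarrow\quad x_t\in R_r\cap(A_t\setminus A_{t\smf1}).
\end{equation}
Informally, a branch can add a separator to $R_t$ only by giving up one of the oldest members of $R_t$ outside that separator.

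\begin{lemma}\label{small}
$|R_t|\leq\kappa$ for every $t\in U$.
\end{lemma}

\begin{proof}
Let $t$ be a counterexample of minimal length. As $R_\emptyset=\emptyset$ and $R_{s\smf i}\subseteq R_s\cup S_s$, the length of $t$ is a limit ordinal. So $R_t$ is the increasing union of the sets $R_r\cap A_t$ for $r<t$. An increasing union of sets of size less than $\kappa$ has size at most $\kappa$. Hence there is $r<t$ with $|R_r\cap A_t|\geq\kappa$, while $|R_r|\leq\kappa$ by minimality.

Let $I=\{s:r\leq s\text{ and }s\smf1\leq t\}$. If $s\in I$ then $R_r\cap A_s\supseteq R_r\cap A_t$ is too large to be contained in $S_s$. So $x_s\in R_r\cap(A_s\setminus A_{s\smf1})$ by \eqref{rule}. The sets $A_s\setminus A_{s\smf1}$ for $s\in I$ are pairwise disjoint, and therefore $|I|\leq|R_r|\leq\kappa$. But
$$R_t\subseteq R_r\cup\bigcup_{s\in I}S_s,$$
so $|R_t|\leq\kappa$, a contradiction.
\end{proof}

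\begin{definition}
The \emph{home} $h(x)$ of a vertex $x$ is the leaf of $U$ reached as follows. Start at $\emptyset$ and take unions at limit steps. From a non-leaf $t$, move to $t\smf0$ if $x\in A_{t\smf0}$, and to $t\smf1$ otherwise.
\end{definition}

Clearly $x\in A_{h(x)}$. If $x\in A_t$, then $t\leq h(x)$ fails exactly when $x\in S_s$ for some $s$ with $s\smf1\leq t$. Hence, for every $t\in U$,
\begin{equation}\label{home}
t\leq h(x)\quad\Longleftrightarrow\quad x\in A_t\setminus R_t .
\end{equation}

\begin{lemma}\label{cross}
Let $G'$ be the graph on $V$ consisting of those edges $\{x,y\}$ of $G$ for which $h(x)\neq h(y)$. Then $\Col(G')\leq\kappa^+$.
\end{lemma}

\begin{proof}
For $x,y\in V$ let $t(x,y)$ be the longest $t\leq h(x)$ with $y\in A_t$. It exists because we took intersections at limit steps. Put
$$\Phi(x,y)=R_{h(x)}\cup S_{t(x,y)}.$$
This set has size at most $\kappa$ by Lemma \ref{small}. We verify the hypothesis of Lemma \ref{closure} for $G'$. Suppose that $W$ is closed, $v\notin W$, and the set $D$ of $G'$-neighbours of $v$ in $W$ has size greater than $\kappa$.

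If $s,s'\in U$ are incomparable, then $A_s\cap A_{s'}$ is contained in the separator chosen at their longest common initial segment, so it has size less than $\kappa$. Hence the nodes $s$ with $D\cup\{v\}\subseteq A_s$ form a chain. The union $t$ of this chain is again such a node, and so it is the largest one. By Lemma \ref{small} we can pick $x\in D\setminus R_t$, and then $t\leq h(x)$ by \eqref{home}.

Suppose first that $t$ is a leaf, so $t=h(x)$. Then $R_t\subseteq\Phi(x,x)\subseteq W$, so $v\in A_t\setminus R_t$. By \eqref{home} we get $h(v)=t=h(x)$. This is impossible, as $\{x,v\}$ is an edge of $G'$.

So $t$ is not a leaf. If $v\notin S_t$, then one of the two sides contains $v$ and all its neighbours in $A_t$, contrary to the maximality of $t$. Hence $v\in S_t$. Let $i<2$ be such that $t\smf i\leq h(x)$. We have $v\in A_{t\smf i}$, so by maximality there is $y\in D\setminus A_{t\smf i}$. Then $t=t(x,y)$, and therefore $v\in S_t\subseteq\Phi(x,y)\subseteq W$. This is again a contradiction.
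\end{proof}

We can now prove that Theorem \ref{main} is optimal.

\begin{theorem}\label{main2}
Let $\kappa$ be an infinite cardinal and let $G$ be a graph.
\begin{enumerate}
\item If $G$ has no $\kappa$-connected subgraph, then $\Chr(G)\leq\Col(G)\leq\kappa^+$.
\item If $\lambda\geq\kappa^+$ is a cardinal and $\Chr(G)>\lambda$, then $G$ has a $\kappa$-connected subgraph $H$ with $\Chr(H)>\lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) In this case $|A_t|<\kappa$ for every leaf $t$. Since $h^{-1}(t)\subseteq A_t$, each vertex lies on fewer than $\kappa$ edges of $G$ that are not in $G'$. So the well ordering given by Lemma \ref{cross} also witnesses $\Col(G)\leq\kappa^+$.

(2) Suppose that every $\kappa$-connected subgraph of $G$ has chromatic number at most $\lambda$. Then $\Chr(G[A_t])\leq\lambda$ for every leaf $t$. So there is $f:V\to\lambda$ which is good on each of the disjoint sets $h^{-1}(t)$. By Lemma \ref{cross} there is a good colouring $g:V\to\kappa^+$ of $G'$. Then $v\mapsto(f(v),g(v))$ is a good colouring of $G$ with at most $\lambda$ colours.
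\end{proof}

\begin{corollary}
Let $\kappa$ and $\lambda$ be infinite cardinals.
\begin{enumerate}
\item Every graph of chromatic number $\lambda$ has a $\kappa$-connected subgraph iff $\lambda>\kappa^+$.
\item Every graph of chromatic number $\lambda$ has a $\kappa$-connected subgraph of chromatic number $\lambda$ iff $\lambda>\kappa^+$ and $\lambda$ is a successor cardinal.
\end{enumerate}
\end{corollary}

\begin{proof}
The positive statements follow from Theorem \ref{main2}. If $\lambda=\mu^+\leq\kappa^+$, then $X_\mu$ has no $\mu$-connected subgraph, and hence no $\kappa$-connected one. If $\lambda$ is $\omega$ or an uncountable limit cardinal, consider the disjoint union of the complete graphs $K_\mu$ for $\mu<\lambda$. It has chromatic number $\lambda$, and its connected subgraphs have size less than $\lambda$. So it is a counterexample in (2), and also in (1) when $\lambda\leq\kappa$.
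\end{proof}

\section{An example without short odd cycles}\label{odd}

We return to the notation of Section \ref{example}. The graph $H_{\omega,\omega+2}$ has distinct vertices $x_i,y_i$ (for $i<\omega$) and $z,z'$, where $x_i$ is joined to $z$, to $z'$ and to all $y_j$ with $j\geq i$. Uncountably chromatic graphs omitting it were constructed under CH by Hajnal and Komj\'ath \cite{HK}, and in ZFC by Soukup \cite{soukup}.

\begin{lemma}\label{half}
$X_\omega$ contains no copy of $H_{\omega,\omega+2}$.
\end{lemma}

\begin{proof}
Let $u\neq w$ be vertices, and suppose first that $a(u)\leq a(w)$. By Observation \ref{basic}(2), no set $C_y$ contains both of them, so all their common neighbours lie in $C_u$. If $a(u)<a(w)$, then these neighbours lie in the cone $V_{a(u)\smf q}$ that contains $w$, so there is at most one. If $u=(t,b)$ and $w=(t,b')$, then a common neighbour $c_n(u)$ is also in $C_w$, which forces $b\uhp n=b'\uhp n$. In both cases $u$ and $w$ have only finitely many common neighbours.

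Next suppose that $a(u)$ and $a(w)$ are incomparable, and let $y$ be a common neighbour. Then $a(y)$ is below both addresses, so $u,w\in C_y$. By Observation \ref{basic}(2), $a(y)$ is the longest common initial segment of $a(u)$ and $a(w)$.

In a copy of $H_{\omega,\omega+2}$, the vertices $z$ and $z'$ have the infinitely many common neighbours $x_i$. So their addresses are incomparable, and $a(x_0)=a(x_1)$. But then $x_0$ and $x_1$ cannot have the infinitely many common neighbours $y_j$, $j\geq1$.
\end{proof}

\begin{theorem}\label{hom}
Let $K$ be a graph of size and chromatic number $\kappa^+$. Then $X_\kappa$ has a spanning subgraph $Y$ with $\Chr(Y)=\kappa^+$ which admits a homomorphism into $K$.
\end{theorem}

\begin{proof}
We may assume that the vertex set of $K$ is $\kappa^+$. Give $v=(t,b)$ the label $\ell(v)=b(0)$ if $b(0)<\kappa^+$, and $\ell(v)=0$ otherwise. Let $Y$ consist of those edges of $X_\kappa$ whose ends have labels adjacent in $K$. Then $\ell$ is a homomorphism from $Y$ to $K$, and $\Chr(Y)\leq\kappa^+$.

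Suppose that $f:V\to\kappa\setminus\{0\}$ is a good colouring of $Y$. Using Lemma \ref{stable}, choose a $\leq$-increasing sequence $(t_\xi:\xi<\kappa^+)$ in $T$ and sets $D_\xi\subseteq\kappa\setminus\{0\}$ such that
$$f[\ell^{-1}(\xi)\cap V_s]=D_\xi\quad\text{for all }s\geq t_\xi.$$
Fix $\xi<\kappa^+$, and let $E_\xi$ be the union of the sets $D_\zeta$ over all neighbours $\zeta<\xi$ of $\xi$ in $K$. We define $b\in{}^\kappa\Lambda$ by recursion, starting with $b(0)=\xi$. Given $b\uhp\alpha$ with $\alpha>0$, let $s=t_\xi\smf(b\uhp\alpha)$. If $\alpha\in E_\xi$, then $\alpha\in D_\zeta$ for some neighbour $\zeta<\xi$ of $\xi$. As $s\geq t_\zeta$, we can choose $b(\alpha)$ so that $e_s(b(\alpha))$ has label $\zeta$ and colour $\alpha$. If $\alpha\notin E_\xi$, let $b(\alpha)=0$.

The vertex $v_\xi=(t_\xi,b)$ has label $\xi$, and it has a neighbour in $Y$ of every colour in $E_\xi$. So $f(v_\xi)\in D_\xi\setminus E_\xi$. It follows that $\xi\mapsto f(v_\xi)$ is a good colouring of $K$ with at most $\kappa$ colours, a contradiction.
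\end{proof}

\begin{corollary}
For every infinite $\kappa$ and every $n<\omega$ there is a graph of size $2^\kappa$ and chromatic number $\kappa^+$ with no $\kappa$-connected subgraph and no odd cycle of length at most $n$. For $\kappa=\omega$ it can be chosen to omit $H_{\omega,\omega+2}$ as well.
\end{corollary}

\begin{proof}
By \cite[Theorem 7.4]{EH66} there is a graph $K$ of size and chromatic number $\kappa^+$ with no odd cycle of length at most $n$. A homomorphism maps an odd cycle to a closed walk of the same length, and such a walk contains an odd cycle. Now apply Theorem \ref{hom} and Lemmas \ref{nocon} and \ref{half}.
\end{proof}

\section{Linked sets and complete subgraphs}\label{linked}

In this section we show that the separation property of \cite[Theorem 4.3]{soukup} and \cite{BP} cannot be added to Theorem \ref{main}.

\begin{definition}
Two distinct vertices $x,y$ of a graph $G$ are \emph{linked} iff $G$ contains infinitely many independent paths between them. A set of vertices is \emph{linked} iff any two of its members are.
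\end{definition}

Equivalently, $x$ and $y$ are linked iff for every finite set $F$ there is an $x$--$y$ path whose interior is non-empty and disjoint from $F$.

\begin{obs}\label{maxlinked}
If $B$ is a maximal linked set and $w\notin B$, then $w$ is adjacent or linked to only finitely many members of $B$.
\end{obs}

\begin{proof}
Suppose not. Let $v\in B$ and let $F$ be finite. Pick $y\in B\setminus(F\cup\{v\})$ which is adjacent or linked to $w$. There are a $w$--$y$ path and a $y$--$v$ path whose interiors avoid $F\cup\{v,w\}$. Their union contains a $w$--$v$ path with non-empty interior disjoint from $F$. So $B\cup\{w\}$ is linked, contradicting maximality.
\end{proof}

The next proof uses a decomposition in the spirit of the normal tree orders of Brochet and Diestel \cite{BD}.

\begin{lemma}\label{press}
Suppose that $G$ has no uncountable linked set and that $\Chr(G[N(x)])\leq\omega$ for every vertex $x$. Then $\Chr(G)\leq\omega$.
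\end{lemma}

\begin{proof}
We partition the vertices into levels $L_\alpha$ by recursion. Let $\mc C_\alpha$ be the family of vertex sets of the components of $G-\bigcup_{\beta<\alpha}L_\beta$. We check below that $N(C)$ is linked for each $C\in\mc C_\alpha$. Extend $N(C)$ to a maximal linked set $B(C)$, which is countable by assumption. Take a countable elementary submodel $M_C$ of a sufficiently large $H(\theta)$ with $G,C,B(C)\in M_C$, and note that $B(C)\subseteq M_C$. Put
$$P(C)=C\cap M_C\qquad\text{and}\qquad L_\alpha=\bigcup\{P(C):C\in\mc C_\alpha\}.$$
Each $P(C)$ is non-empty, so every vertex $v$ eventually receives a level $\lev(v)$.

Let us check that the sets $N(C)$ are linked. At stage $0$ they are empty. If $\alpha$ is a limit and $C\in\mc C_\alpha$, then any two members of $N(C)$ lie in $N(C^*)$ for some $C^*\supseteq C$ from an earlier stage. Finally, let $C'\in\mc C_{\alpha+1}$ and $C'\subseteq C\in\mc C_\alpha$. Then $C'\cap M_C=\emptyset$ and $N(C')\subseteq N(C)\cup P(C)\subseteq M_C$. If distinct $x,y\in N(C')$ were not linked, then by elementarity a finite set $F\subseteq M_C$ would witness this. An $x$--$y$ path through $C'$ shows that there is no such $F$.

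Call a vertex $v\in P(C)$ \emph{heavy} if $v\in B(C)$, and \emph{light} otherwise. The neighbours of $v$ on lower levels are in $N(C)\subseteq B(C)$, and those on its own level are in $P(C)$. By Observation \ref{maxlinked}, a light vertex has only finitely many neighbours on lower levels. Ordering the light vertices level by level, with each $P(C)$ in type at most $\omega$, shows that they span a graph of colouring number at most $\omega$.

The heavy vertices can be partitioned into countably many sets $Z$, each of which has at most one point in every $P(C)$ and meets only even levels or only odd levels. It suffices to prove $\Chr(G[Z])\leq\omega$ for such a set $Z$. Note that adjacent vertices of $Z$ are on different levels.

Call $K\in\mc C_{\alpha+2}$ \emph{marked} if $N(K)$ contains a vertex of $Z\cap L_\alpha$. This vertex lies in $P(C)$ for the set $C\in\mc C_\alpha$ containing $K$, so it is unique. We denote it by $x_K$.

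\begin{claim}\label{fin}
If $K$ is marked then $N(K)\cap Z$ is finite.
\end{claim}

\begin{proof}
Let $K\in\mc C_{\alpha+2}$ and $K\subseteq C'\subseteq C$ with $C'\in\mc C_{\alpha+1}$ and $C\in\mc C_\alpha$. The set $Z$ misses $L_{\alpha+1}$, the vertex $x_K$ is heavy, and the members of $N(K)$ below level $\alpha$ are in $N(C)$. So $N(K)\cap Z\subseteq B(C)$. As $G[C']$ is connected, there is a vertex $w\in N(K)\cap P(C')$. It is not in $M_C$, hence not in $B(C)$, and it is linked to all other members of $N(K)$. Now apply Observation \ref{maxlinked}.
\end{proof}

Let $Z'$ be the set of $v\in Z$ which have a neighbour in $Z$ on a lower level. Then $Z\setminus Z'$ is independent. For $v\in Z'$ let $x(v)$ be a neighbour of $v$ in $Z$ of least level, say $\alpha$, and let $K_v$ be the member of $\mc C_{\alpha+2}$ containing $v$. Thus $K_v$ is marked and $x_{K_v}=x(v)$.

By recursion on the stages, choose $g(K)\in\omega$ for each marked $K$ so that
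\begin{enumerate}
\item[(a)] $g(K)\neq g(K^*)$ whenever $K^*\supsetneq K$ is marked and $x_{K^*}\in N(K)$;
\item[(b)] $g(K)\neq g(K_u)$ if $u=x_K$ belongs to $Z'$.
\end{enumerate}
In (a), the set $K^*$ is determined by $K$ and $x_{K^*}$. So by Claim \ref{fin} only finitely many values have to be avoided, and all of them were defined at earlier stages.

\begin{claim}\label{same}
If $u,v\in Z'$ are adjacent and $g(K_u)=g(K_v)$, then $x(u)=x(v)$.
\end{claim}

\begin{proof}
Say $\alpha=\lev(u)<\lev(v)$, so that $\lev(x(v))\leq\alpha$. If equality holds, then $u=x_{K_v}$ by uniqueness, and this contradicts (b). So both $\lev(x(u))+2$ and $\lev(x(v))+2$ are at most $\alpha$. The member of $\mc C_\alpha$ containing $u$ and $v$ is therefore contained in both $K_u$ and $K_v$, and these two sets are nested. If $K_v\subsetneq K_u$, then $x(u)\in N(K_v)$ because $u\in K_v$, and this contradicts (a). The case $K_u\subsetneq K_v$ is symmetric. So $K_u=K_v$, and hence $x(u)=x(v)$.
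\end{proof}

For each vertex $x$ fix a good colouring $f_x:N(x)\to\omega$. By Claim \ref{same}, the map $v\mapsto(g(K_v),f_{x(v)}(v))$ is a good colouring of $G[Z']$ with countably many colours.
\end{proof}

\begin{theorem}
Every uncountably chromatic graph contains either an infinite complete subgraph or an uncountable linked set.
\end{theorem}

\begin{proof}
Suppose that $G_0$ is uncountably chromatic and has no uncountable linked set. The second property passes to subgraphs. So by Lemma \ref{press} we can choose, for $n<\omega$, a vertex $x_n$ of $G_n$ whose neighbours in $G_n$ induce an uncountably chromatic graph $G_{n+1}$. The vertices $x_n$ are pairwise adjacent.
\end{proof}

\section{Remarks}\label{remarks}

The graph $X_\omega$ has size $\mathfrak c=2^\omega$, and ZFC does not provide a smaller example. This follows from a routine application of Martin's Axiom, which we include for completeness. Compare Komj\'ath's result under PFA in \cite{K88}.

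\begin{prop}\label{MA}
Assume Martin's Axiom. Then every uncountably chromatic graph $G$ of size less than $\mathfrak c$ has an $\omega$-connected subgraph.
\end{prop}

\begin{proof}
The poset of finite partial good colourings of $G$ with values in $\omega$ is not ccc, since otherwise Martin's Axiom would give $\Chr(G)\leq\omega$. Applying the $\Delta$-system lemma to an uncountable antichain, we find $n<\omega$ and pairwise disjoint sets $\{a^i_\xi:i<n\}$, for $\xi<\omega_1$, any two of which are joined by an edge.

Fix a non-principal ultrafilter $\mc U$ on $\omega$. There are $i,j<n$ and an uncountable $I\subseteq\omega_1\setminus\omega$ such that, for all $\xi\in I$,
$$N_\xi=\{m<\omega:a^i_m\text{ is adjacent to }a^j_\xi\}\in\mc U .$$
Let $B$ be the set of $m<\omega$ which lie in $N_\xi$ for uncountably many $\xi\in I$. Then $J=\{\xi\in I:N_\xi\subseteq B\}$ contains all but countably many members of $I$. Any two vertices of $\{a^j_\xi:\xi\in J\}$ have infinitely many common neighbours in $\{a^i_m:m\in B\}$, and each vertex of the second set has infinitely many neighbours in the first. So the union of these two sets spans an $\omega$-connected subgraph.
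\end{proof}

Under CH, on the other hand, $X_\omega$ has size $\omega_1$. Hence the statement that every graph of size and chromatic number $\omega_1$ has an $\omega$-connected subgraph is independent of ZFC. We do not know the answer to the following question.

\begin{prob}
Is the least size of an uncountably chromatic graph without $\omega$-connected subgraphs equal to one of the classical cardinal characteristics of the continuum?
\end{prob}

\end{document}
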